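# Sharp distortion rates for the Hilbert shift quotient

Claude

*Autonomous unpublished manuscript*

**Abstract.** Das and Rosendal proved that the quotient of the unit sphere of $\ell^2(\mathbb Z)$ by the bilateral shift has infinite Hilbert distortion. We determine the rate of divergence. Signals of length $n$ require distortion $\Theta(\sqrt{\log n})$, and the worst $N$-point subsets require distortion $\Theta(\sqrt{\log N})$. We also rule out uniform embeddings. The upper bounds come from two general theorems: $c_2(V/G)=O(\sqrt{\log|G|})$ for every finite orthogonal group $G$, and $c_2(X)=O(M\sqrt{\log|X|})$ for every finite metric space with Markov type 2 constant $M$. Finally, every flat $n$-torus has Hilbert distortion $O(\sqrt n)$, which is optimal.

## 1. Introduction

For a metric space $X$, let $c_2(X)$ and $c_1(X)$ be the infimal distortions of its embeddings into Hilbert space and into $L_1$. We have $c_1\le c_2$ for separable $X$. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide universal constants. Orbit spaces carry the metric $d([x],[y])=\inf_g\|x-gy\|$, and $T_u$ denotes translation of functions by $u$.

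Let $\Sigma=\mathbb S(\ell^2(\mathbb Z;\mathbb R))/\mathbb Z$. Let $\Sigma_n\subset\Sigma$ consist of the classes of unit vectors supported in $\{1,\dots,n\}$. The cyclic group $C_n$ acts on $\mathbb R^n$ by cyclic shifts.

### Previous results

Das and Rosendal [DR] proved that $c_2(\Sigma)=\infty$, answering a question of Cahill, Iverson and Mixon [CIM]. They represent finite subsets of the Khot–Naor flat tori [KN] in $\Sigma$, and they state no rate. The best related upper bounds I know are the following.

* For finite orthogonal groups, $c_2(V/G)\lesssim |G|^{5/2}\sqrt{\log(e|G|)}$, by Mixon and Qaddura [MQ]. See also [BDMQV, §1.2.3] and [An, §1.2].
* For $N$-point subsets of $\Sigma$, or of a general space of Markov type 2, there is Bourgain's bound $O(\log N)$ [Bo]. For subsets of $L_p$ with $p>2$, Naor and Ren [NR] proved $O(p^3\sqrt{\log N}\log\log N)$.
* For flat $n$-tori, Agarwal, Regev and Tang [ART] proved $O(\sqrt{n\log n})$. The worst-case lower bound is $\Omega(\sqrt n)$ [KN].

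### New results

**Theorem 1.** *Let $p\in\{1,2\}$ and $n,N\ge2$.*

**(a)** $c_p(\Sigma_n)\asymp c_p(\mathbb R^n/C_n)\asymp\sqrt{\log n}$.

**(b)** $\sup\{c_p(Y):Y\subset\Sigma,\ |Y|\le N\}\asymp\sqrt{\log N}$. *The same holds with $\ell^2(\mathbb Z)/\mathbb Z$ in place of $\Sigma$.*

**(c)** *For every finite metric space $(Y,\rho)$, the space $(Y,\sqrt{2-2e^{-\rho}})$ embeds isometrically into $\Sigma$. If $B$ is a Hilbert space, $L_1$, or any Banach space of nontrivial type, then $\Sigma$ has no uniform embedding into $B$, and $\ell^2(\mathbb Z)/\mathbb Z$ has no coarse embedding into $B$.*

Each part implies the main theorem of [DR]. The upper bounds follow from the next two theorems.

**Theorem 2.** *If a finite group $G$ with $|G|\ge2$ acts orthogonally on a real Hilbert space $V$, then $c_2(V/G)\lesssim\sqrt{\log|G|}$.*

Following Ball [Ba], $X$ has *Markov type 2 with constant $M\ge1$* if
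$$\mathbb E\,d(\varphi(Z_j),\varphi(Z_0))^2\le M^2j\;\mathbb E\,d(\varphi(Z_1),\varphi(Z_0))^2$$
for every stationary reversible Markov chain $(Z_j)$ on a finite set, every map $\varphi$ from that set to $X$, and every $j\ge1$.

**Theorem 3.** *If $X$ has $N\ge2$ points and has Markov type 2 with constant $M$, then $c_2(X)\lesssim M\sqrt{\log N}$.*

Theorem 1 shows that the dependence on $|G|$ and on $N$ is optimal. The two theorems also have consequences beyond shifts.

* Unordered $n$-tuples of points in a Hilbert space embed with distortion $O(\sqrt{n\log n})$. The previous dimension-free bound was $O(n^2)$; see [An, §1.3].
* For $p\ge2$, the space $L_p$ has Markov type 2 with constant $O(\sqrt p)$ [NPSS]. So its $N$-point subsets have $c_2\lesssim\sqrt{p\log N}$. This is $o(\log N)$ when $p=o(\log N)$, which proves Conjecture 1.2 of [NR].
* Nonnegatively curved Alexandrov spaces have Markov type 2 with a universal constant [Oh]. So their $N$-point subsets have $c_2\lesssim\sqrt{\log N}$.

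The last result is independent of the others. It closes the gap for flat tori that is noted in [DR].

**Theorem 4.** *Every full-rank lattice $L\subset\mathbb R^n$ satisfies $c_2(\mathbb R^n/L)\lesssim\sqrt n$.*

## 2. Gluing scales

The idea of charging each scale to local volume growth comes from measured descent [KLMN]; see also [CNR]. We need the following version.

A *growth function* on a metric space $X$ is a map $\nu:X\times(0,\infty)\to[1,N]$ that is nondecreasing in its second variable and satisfies
$$\nu(x,r)\le\nu(y,r+2d(x,y)).$$
For $k\in\mathbb Z$ and $h\in\{1,2,4,8,\dots\}$, put
$$\lambda_k(x)=\log_2\frac{\nu(x,2^{k+5})}{\nu(x,2^k)},\qquad A_{k,h}=\{x:h\le\lambda_k(x)<2h\}.$$
Since $\sum_k\lambda_k(x)\le5\log_2N$, each point lies in finitely many of these sets.

**Lemma 5.** *Let $K\ge1$. For each nonempty $A_{k,h}$, let $f_{k,h}$ be a $K\sqrt h\,2^{-k}$-Lipschitz map from $X$ to the unit ball of a Hilbert space. Then there is a Hilbert-valued map $F$ on $X$ with $\operatorname{Lip}(F)\lesssim K\sqrt{\log N}$ and*
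$$\|F(x)-F(y)\|\ge2^{k-3}\|f_{k,h}(x)-f_{k,h}(y)\|\qquad(x\in A_{k,h},\ y\in X).\tag{1}$$

*Proof.* Define
$$\chi_{k,h}(x)=\big(2^{k-2}-d(x,A_{k,h})\big)_+,\qquad F=\bigoplus_{k,h}\chi_{k,h}\cdot(1,f_{k,h}).$$
The $(k,h)$ summand has Lipschitz constant at most $\sqrt2+K\sqrt h/4\le2K\sqrt h$.

If $\chi_{k,h}(x)>0$, then some $z\in A_{k,h}$ has $d(x,z)<2^{k-2}$, and so
$$h\le\lambda_k(z)\le\log_2\frac{\nu(x,2^{k+6})}{\nu(x,2^{k-1})}.$$
Summing the geometric series in $h$ and then telescoping in $k$ gives
$$\sum_{(k,h):\,\chi_{k,h}(x)>0}h\le14\log_2N.$$
Thus $F$ is well defined. Only summands that are nonzero at $x$ or at $y$ contribute to $F(x)-F(y)$. Hence $\operatorname{Lip}(F)^2\le112K^2\log_2N$.

For $x\in A_{k,h}$, dropping the indices, we have
$$2^{k-2}\|f(x)-f(y)\|\le\|\chi(x)f(x)-\chi(y)f(y)\|+|\chi(x)-\chi(y)|\le2\|F(x)-F(y)\|.\qquad\square$$

## 3. Finite groups: proof of Theorem 2

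Hilbert distortion is determined by finite subsets [CIM, Proposition 31]. Finitely many orbits span a finite-dimensional invariant subspace, so we may assume $\dim V<\infty$. Put
$$\nu(x,r)=\#\{g\in G:|gx-x|\le r\}.$$
This depends only on the orbit of $x$, and it is a growth function on $V/G$ with $N=|G|$.

We use square roots of Gaussian mixtures, in the spirit of the Gaussian embeddings of tori in [HR, ART]. For $\sigma>0$, let $\gamma_x$ denote both the Gaussian measure with mean $x$ and covariance $\sigma^2I$, and its density. Put
$$p_x=\frac1{|G|}\sum_g\gamma_{gx},\qquad\Psi_\sigma(x)=\sqrt{p_x}\in L_2(V).$$
The map $\Psi_\sigma$ is $G$-invariant and takes values in the unit sphere. The triangle inequality in $\ell^2(G)$, applied pointwise, gives
$$\|\Psi_\sigma(x)-\Psi_\sigma(y)\|^2\le\|\sqrt{\gamma_x}-\sqrt{\gamma_y}\|^2=2-2e^{-|x-y|^2/(8\sigma^2)}.\tag2$$
So $\Psi_\sigma$ is $1/(2\sigma)$-Lipschitz on $V/G$. By Cauchy–Schwarz,
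$$\int|p_x-p_y|\le2\|\Psi_\sigma(x)-\Psi_\sigma(y)\|.\tag3$$
Finally, if $|w-t|-|w-s|\ge b>0$, then the half-space $\{z:|z-t|\le|z-s|\}$ is at distance at least $b/2$ from $w$. Hence
$$\gamma_w\{z:|z-t|\le|z-s|\}\le e^{-b^2/(8\sigma^2)}.\tag4$$

**Lemma 6.** *There is a universal $c\in(0,1/2)$ with the following property. Let $D=d([x],[y])>0$, $0<\delta\le D/100$ and $\tau>0$. Suppose that, for both $w\in\{x,y\}$:*

*(i) $\nu(w,r)\le\nu(w,\delta)e^{r^2/\tau^2}$ for all $r>0$;*

*(ii) no $g\in G$ satisfies $\delta<|gw-w|\le\tau$.*

*Then, for $\sigma=c\tau$, we have $\|\Psi_\sigma(x)-\Psi_\sigma(y)\|\gtrsim\min\{1,D/\tau\}$.*

*Proof.* Choose the representatives so that $|x-y|=D$.

**Case 1: $\tau\le100D$.** For $w\in\{x,y\}$, let $S_w$ be a maximal subset of $Gw$ with pairwise distances greater than $2\delta$.

Suppose that a ball of radius $r\ge D$ contains distinct points $t_1,\dots,t_q\in S_w$. The sets $\{g:|gw-t_i|\le\delta\}$ are disjoint, and each has $\nu(w,\delta)$ elements. They lie in $\{g:|gw-t_1|\le3r\}$, which has $\nu(w,3r)$ elements. By (i), $q\le e^{9r^2/\tau^2}$.

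Let $E=\{z:\operatorname{dist}(z,S_x)<\operatorname{dist}(z,S_y)\}$. Given $x'\in Gx$, choose $s\in S_x$ with $|x'-s|\le2\delta$. Every $t\in S_y$ has $|x'-t|\ge D$, so $|x'-t|-|x'-s|\ge|x'-t|/2$. Apply (4), and group the points $t$ according to $jD\le|x'-t|<(j+1)D$. This gives
$$\gamma_{x'}(E^c)\le\sum_{t\in S_y}e^{-|x'-t|^2/(32\sigma^2)}\le\sum_{j\ge1}\exp\left[\Big(9(j+1)^2-\frac{j^2}{32c^2}\Big)\frac{D^2}{\tau^2}\right].$$
Since $D/\tau\ge1/100$, this is at most $1/4$ for all sufficiently small $c$. In the same way, $\gamma_{y'}(E)\le1/4$ for $y'\in Gy$. Thus $\int_E(p_x-p_y)\ge1/2$, and (3) finishes this case.

**Case 2: $\tau>100D$.** Let $H=\{g:|gx-x|\le\delta\}$. A product of two elements of $H$ moves $x$ by at most $2\delta\le\tau$, so $H$ is a subgroup by (ii). Each $g\in H$ moves $y$ by at most $\delta+2D\le\tau$, and hence by at most $\delta$.

Let $P=|H|^{-1}\sum_{g\in H}g$, the orthogonal projection onto the $H$-fixed vectors. Then $|Px-x|\le\delta$ and $|Py-y|\le\delta$, so $|P(y-x)|\ge D/2$. The half-space
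$$U=\{z:\langle z-x,P(y-x)\rangle>0\}$$
is $H$-invariant. It has $x$ on its boundary, and contains $y$ at depth $|P(y-x)|$. Therefore
$$\gamma_y(U)-\gamma_x(U)\ge\tfrac16\min\{1,D/\sigma\}.\tag5$$

We now replace $U$ by a $G$-invariant set. Let
$$W=\{z:|z-Px|<|z-gPx|\text{ for all }g\notin H\}.$$
The set $W$ is $H$-invariant and is disjoint from $gW$ for $g\notin H$. So the $G$-invariant set $E=\bigcup_gg(U\cap W)$ satisfies $E\cap W=U\cap W$.

For $g\notin H$ we have $|gx-x|>\tau>100D$. Thus, for $w\in\{x,y\}$,
$$|w-gPx|-|w-Px|\ge|gx-x|-2\delta-4D\ge|gx-x|/2.$$
The point $gPx$ depends only on the coset $gH$, and $|H|=\nu(x,\delta)$. By (4) and (i),
$$\gamma_w(W^c)\le\frac1{|H|}\sum_{g\notin H}e^{-|gx-x|^2/(32\sigma^2)}\le\sum_{j\ge1}e^{(j+1)^2-j^2/(32c^2)}=:\eta(c).$$
Note that $\eta(c)\to0$ as $c\to0$. By Cauchy–Schwarz and the equality in (2),
$$\int_{W^c}|\gamma_x-\gamma_y|\le2\sqrt{\eta(c)}\,\|\sqrt{\gamma_x}-\sqrt{\gamma_y}\|\le4\sqrt{\eta(c)}\min\{1,D/\sigma\}.$$
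Since $E$ is $G$-invariant and agrees with $U$ on $W$, (5) gives
$$\int_E(p_y-p_x)=\gamma_y(E)-\gamma_x(E)\ge\Big(\tfrac16-4\sqrt{\eta(c)}\Big)\min\{1,D/\sigma\}.$$
Fix $c$ small enough for both cases and apply (3). $\square$

*Proof of Theorem 2.* Apply Lemma 5 with $f_{k,h}=\Psi_{c2^k/\sqrt h}$ and $K=1/(2c)$ to obtain $F$. Let $P_G=|G|^{-1}\sum_gg$. The map $F\oplus P_G$ is $O(\sqrt{\log|G|})$-Lipschitz on $V/G$. We show that it contracts distances by at most a universal factor.

First observe that
$$2^{j+1}<|gw-w|\le2^{j+2}\ \text{ for some }g\quad\Longrightarrow\quad\lambda_j(w)\ge1.\tag6$$
Indeed, let $B=\{b\in G:|bw-w|\le2^j\}$. Then $B$ and $gB$ are disjoint, and all their elements move $w$ by at most $2^{j+5}$.

Let $D=d([x],[y])>0$. Choose $k_0$ so that $\delta=2^{k_0+1}$ lies in $(D/200,D/100]$.

Suppose first that $\lambda_j(x)<1$ and $\lambda_j(y)<1$ for all $j\ge k_0$. By (6), every element of $G$ moves $x$ and $y$ by at most $\delta$. Hence $|P_Gx-P_Gy|\ge D-2\delta\ge D/2$.

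Otherwise, consider the pairs $(k,h)$ with $k\ge k_0$ for which $A_{k,h}$ contains $[x]$ or $[y]$. Choose one that minimizes $\tau=2^k/\sqrt h$. We check the hypotheses of Lemma 6.

Let $w\in\{x,y\}$ and $j\ge k_0$. If some displacement $|gw-w|$ lies in $(2^{j+1},2^{j+2}]$, then (6) and minimality give $[w]\in A_{j,h'}$ with $1\le h'\le4^j/\tau^2$. In particular $2^j\ge\tau$, which proves (ii). Whether or not such a displacement exists, we obtain
$$\log_2\frac{\nu(w,2^{j+2})}{\nu(w,2^{j+1})}\le\frac{2\cdot4^j}{\tau^2}.$$
Summing over the $j\ge k_0$ with $2^{j+1}\le r$ proves (i).

Now (1) and Lemma 6 give
$$\|F([x])-F([y])\|\gtrsim2^k\min\{1,D/\tau\}\gtrsim D,$$
because $2^k\ge\tau$ and $2^k\ge D/400$. $\square$

## 4. Markov type: proof of Theorem 3

Balls in this section are closed. The next proof bounds Hellinger energy by entropy production, a principle familiar from the theory of random walks; see, for example, [BDKY]. We truncate the entropy so that the bound depends only on local growth.

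**Lemma 7.** *Let $X$ be finite and have Markov type 2 with constant $M$. Let $r>0$, $h\ge1$ and $A\subset X$, and suppose that $|B(x,32r)|\le4^h|B(x,r)|$ for all $x\in A$. Then there is a map $f$ from $X$ to the unit ball of a Hilbert space such that $\operatorname{Lip}(f)\lesssim M\sqrt h/r$ and*
$$\|f(x)-f(y)\|^2\ge1/18\qquad\text{whenever }x\in A\text{ and }d(x,y)>8r.$$

*Proof.* Let $\mathcal P=\{(x,y):x\in A,\ d(x,y)>8r\}$. We may assume that $\mathcal P$ is nonempty.

**Duality.** The Gram matrices of maps from $X$ to the unit ball form a compact convex set, and each $\|f(x)-f(y)\|^2$ is linear in the Gram matrix. By the separation theorem, it suffices to prove the following, with $C$ universal. Let $\beta$ be a probability measure on $\mathcal P$, and let $w_{xy}=w_{yx}\ge0$ satisfy $\sum_{x,y}w_{xy}d(x,y)^2=1$. Then some map $f$ into the unit ball satisfies both
$$\mathbb E_\beta\|f(x)-f(y)\|^2\ge\frac1{18}\qquad\text{and}\qquad\sum_{x,y}w_{xy}\|f(x)-f(y)\|^2\le\frac{CM^2h}{r^2}.\tag7$$

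**A Markov chain.** Let $m$ be the average of three probability measures on $X$: the two marginals of $\beta$ and the uniform measure. Define
$$\mathcal Lg(x)=\frac1{m(x)}\sum_yw_{xy}\big(g(y)-g(x)\big),\qquad P_t=e^{t\mathcal L}.$$
For large $j$, the matrix $I+t\mathcal L/j$ is stochastic and reversible with respect to $m$. Its mean squared step length is $t/j$. Applying Markov type to $j$ steps and letting $j\to\infty$ gives
$$\sum_{x,y}m(x)P_t(x,y)d(x,y)^2\le M^2t.$$
Put $t_0=r^2/(96M^2)$ and $\varepsilon_t(x)=P_t(x,X\setminus B(x,r))$. For $t\le t_0$,
$$\mathbb E_\beta[\varepsilon_t(x)+\varepsilon_t(y)]\le3M^2t/r^2\le1/32.$$
Consequently,
$$\beta\{(x,y):\varepsilon_t(x)+\varepsilon_t(y)\le1/16\}\ge1/2.\tag8$$

**The maps.** Let $S$ be a maximal subset of $A$ with pairwise distances greater than $2r$. Partition $\{v:d(v,S)\le3r\}$ into cells $(E_z)_{z\in S}$ by assigning each point to a nearest element of $S$. For $x\in A$, put $S_x=S\cap B(x,4r)$. Then
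$$B(x,r)\subset\bigcup_{z\in S_x}E_z\subset B(x,7r),\qquad|S_x|\le4^h.\tag9$$
For the last bound, note that the balls $B(z,r)$ with $z\in S_x$ are disjoint subsets of $B(x,5r)$. Each has at least $4^{-h}|B(z,32r)|\ge4^{-h}|B(x,5r)|$ points.

Set $\delta=4^{-h}/16$ and $u_t(x,z)=P_t(x,E_z)$, and define
$$f_t(x)=\Big(\sqrt{u_t(x,z)+\delta}-\sqrt\delta\Big)_{z\in S}\in\ell^2(S).$$
Each coordinate is nonnegative and lies between $\sqrt{u_t}-\sqrt\delta$ and $\sqrt{u_t}$. In particular, $\|f_t(x)\|\le1$.

Take $(x,y)$ in the event (8), and restrict to the coordinates in $S_x$. By (9), the restriction of $f_t(x)$ has norm at least $\sqrt{15/16}-1/4$. Since $B(y,r)$ misses $B(x,7r)$, the restriction of $f_t(y)$ has norm at most $1/4$. So $\|f_t(x)-f_t(y)\|\ge1/3$. The first inequality in (7) therefore holds for every $f_t$ with $t\le t_0$.

**Entropy.** Let $\phi(u)=\int_0^u\log(1+v/\delta)\,dv$ and
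$$\mathcal E(t)=\sum_xm(x)\sum_z\phi(u_t(x,z)).$$
Since $\sum_zu_t(x,z)\le1$, we have $0\le\mathcal E(t)\le\log(1+1/\delta)\lesssim h$. Use $\partial_tu_t(\cdot,z)=\mathcal Lu_t(\cdot,z)$, the symmetry of $w$, and the inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$. They give
$$-\mathcal E'(t)=\frac12\sum_{x,y,z}w_{xy}\big(u_t(x,z)-u_t(y,z)\big)\log\frac{u_t(x,z)+\delta}{u_t(y,z)+\delta}\ge2\sum_{x,y}w_{xy}\|f_t(x)-f_t(y)\|^2.$$
Integrating over $[0,t_0]$ shows that some $f_t$ with $t\le t_0$ satisfies the second inequality in (7) as well. $\square$

*Proof of Theorem 3.* Use the growth function $\nu(x,r)=|B(x,r)|$. Lemma 7, with $r=2^k$ and $A=A_{k,h}$, supplies maps $f_{k,h}$. Lemma 5 then gives $F$ with $\operatorname{Lip}(F)\lesssim M\sqrt{\log N}$.

Given $x\ne y$, choose $r=2^k$ with $8r<d(x,y)\le16r$. We may assume that $|B(x,r)|\le|B(y,r)|$. These two balls are disjoint and lie in $B(x,32r)$, so $\lambda_k(x)\ge1$. Hence $x\in A_{k,h}$ for some $h$, and (1) gives $\|F(x)-F(y)\|\gtrsim r\gtrsim d(x,y)$. $\square$

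## 5. The shift quotient: proof of Theorem 1

### 5.1. Upper bounds in (a) and (b)

Let $f,g$ be supported in $\{1,\dots,n\}$, and pad them with zeros to length $2n$. Their cyclic correlations are then the numbers $\langle f,T_tg\rangle$ with $-n<t\le n$. These include the value $0$, at $t=n$, and all remaining correlations on $\mathbb Z$ are $0$. So padding preserves quotient distances, and $\Sigma_n$ embeds isometrically into $\mathbb R^{2n}/C_{2n}$. Theorem 2 gives the upper bounds in (a).

Finitely supported vectors are dense. Hence every finite subset of $\ell^2(\mathbb Z)/\mathbb Z$ embeds into spaces $\mathbb R^{2n}/C_{2n}$ with distortion arbitrarily close to $1$. The upper bound in (b) now follows from Theorem 3, because $V/G$ has Markov type 2 with constant $1$ for finite $G$. We recall the lifting argument for this fact; compare [Zo].

Consider a stationary reversible chain with symmetric one-step joint law $q(i,j)$, and a map $i\mapsto[x_i]$. Let
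$$G_{ij}=\{g:|x_i-gx_j|=d([x_i],[x_j])\},$$
so that $G_{ji}=G_{ij}^{-1}$. The symmetric law
$$\tilde q\big((i,g),(j,g')\big)=\frac{q(i,j)\,\mathbf 1[g^{-1}g'\in G_{ij}]}{|G|\,|G_{ij}|}$$
defines a stationary reversible chain that projects to the original one. Under $(i,g)\mapsto gx_i$, its one-step distances equal the original ones, and its distances over several steps dominate the original ones. Hilbert space has Markov type 2 with constant $1$ [Ba], so the claim follows.

### 5.2. Lower bounds in (a)

We use the Fourier method of Khot and Naor [KN] on a torus of signals of dimension about $\log n$. We may assume that $n$ is large. Put $k=\lceil16\log n\rceil$.

**Choice of frequencies.** For every $b>0$, the number of $v\in\mathbb Z^k$ with $|v|^2\le\varepsilon k$ is at most $e^{b\varepsilon k}\big(\sum_{j\in\mathbb Z}e^{-bj^2}\big)^k$. Fix a large universal $b$, and then a small universal $\varepsilon\in(0,1)$, so that this is at most $e^{k/64}\le2n^{1/4}$.

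Choose $a$ uniformly from $\{0,\dots,n-1\}^k$. For each such $v\ne0$, the probability that $\langle v,a\rangle\equiv0\pmod n$ is at most $\sqrt k/n$. This is because a congruence $v_ja_j\equiv s$ with $v_j\ne0$ has at most $|v_j|$ solutions. By a union bound, we can fix $a$ such that
$$v\in\mathbb Z^k\setminus\{0\},\quad\langle v,a\rangle\equiv0\pmod n\quad\Longrightarrow\quad|v|^2>\varepsilon k.\tag{10}$$
For large $n$ we have $\varepsilon k\ge4$. The $2k$ residues $\pm a_j$ are then distinct and nonzero.

**The signals.** For $\theta\in\mathbb T^k=\mathbb R^k/\mathbb Z^k$ and $t\in\mathbb Z/n\mathbb Z$, set
$$f_\theta(t)=\sqrt{\frac2{kn}}\sum_{j=1}^k\cos2\pi\Big(\theta_j+\frac{a_jt}n\Big).$$
These are unit vectors of mean zero, and
$$\langle f_\theta,f_{\theta'}\rangle=\frac1k\sum_j\cos2\pi(\theta_j-\theta_j'),\qquad f_{\theta+a/n}(t)=f_\theta(t+1).$$

Let $\theta,\theta',\xi$ be independent, with $\theta,\theta'$ uniform on $\mathbb T^k$ and $\xi$ centered Gaussian with covariance $I/k$. By Hoeffding's inequality, each cyclic correlation of $f_\theta$ and $f_{\theta'}$ exceeds $1/2$ with probability at most $e^{-k/8}\le n^{-2}$. Also $\|f_{\theta+\xi}-f_\theta\|^2\le4\pi^2|\xi|^2/k$. Thus
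$$\mathbb P\big(d([f_\theta],[f_{\theta'}])\ge1\big)\ge\frac12,\qquad\mathbb E\,d([f_\theta],[f_{\theta+\xi}])^2\le\frac{4\pi^2}k.\tag{11}$$

**A Poincaré inequality.** Let $\Phi$ be a bounded Borel map from $\mathbb T^k$ to a separable Hilbert space, invariant under translation by $a/n$. By (10), $\hat\Phi(v)=0$ when $0<|v|^2\le\varepsilon k$. Parseval's identity gives
$$\mathbb E\|\Phi(\theta+\xi)-\Phi(\theta)\|^2=2\sum_v\big(1-e^{-2\pi^2|v|^2/k}\big)\|\hat\Phi(v)\|^2\gtrsim\mathbb E\|\Phi(\theta)-\Phi(\theta')\|^2.$$
The square root of the $L_1$ metric embeds isometrically into Hilbert space. So bounded Borel invariant maps into $L_1$ satisfy
$$\mathbb E\|\Phi(\theta)-\Phi(\theta')\|_1\lesssim\mathbb E\|\Phi(\theta+\xi)-\Phi(\theta)\|_1.\tag{12}$$
Apply this to $\Phi(\theta)=\varphi([f_\theta])$, where $\varphi:\mathbb R^n/C_n\to L_1$ is noncontracting and $D$-Lipschitz. By (11), $1\lesssim D/\sqrt k$. Hence $c_1(\mathbb R^n/C_n)\gtrsim\sqrt{\log n}$.

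**Transfer to $\Sigma$.** For a unit vector $f\in\mathbb R^n$, let $Jf=n^{-1/2}(f,\dots,f)$, with $n$ copies. This is a unit vector supported in $\{1,\dots,n^2\}$.

Let $R(t)$ be the cyclic correlation at shift $t$ of two mean-zero unit vectors $f,g$. Its average over $t$ is zero, so $\max R\ge0$. The overlap of $Jf$ and $T_tJg$ consists of $q\le n$ full periods and at most one partial period. Hence
$$\big|\langle Jf,T_tJg\rangle-(q/n)R(t)\big|\le1/n.$$
For $0\le t<n$ we have $q\ge n-1$. So the two maximal correlations differ by at most $2/n$, and
$$\big|d([Jf],[Jg])^2-d([f],[g])^2\big|\le4/n.\tag{13}$$

Let $f_\theta^*$ be the lexicographically largest cyclic shift of $f_\theta$. If $\varphi:\Sigma_{n^2}\to L_1$ is noncontracting and $D$-Lipschitz, then (12) applies to $\Phi(\theta)=\varphi([Jf_\theta^*])$. By (11) and (13),
$$1\lesssim D\sqrt{1/k+1/n}.$$
So $c_1(\Sigma_{n^2})\gtrsim\sqrt{\log n}$. The spaces $\Sigma_n$ increase with $n$, and this completes the proof of (a).

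### 5.3. The isometric embedding in (c)

This is an analogue of the snowflake universality of Wasserstein space proved by Andoni, Naor and Neiman [ANN]. Given a finite metric space $(Y,\rho)$ with at least two points, we construct finitely supported unit vectors $f_x\in\ell^2(\mathbb Z)$ with
$$\max_{t\in\mathbb Z}\langle f_x,T_tf_y\rangle=e^{-\rho(x,y)}\qquad(x,y\in Y).\tag{14}$$
This says exactly that $d([f_x],[f_y])^2=2-2e^{-\rho(x,y)}$.

**Step 1: flows.** Let $E$ be the edge set of the complete graph on $Y$, oriented arbitrarily. Let $\partial:\mathbb Z^E\to\mathbb Z^Y$ be the boundary map.

For each edge $\alpha$, choose a finitely supported unit vector $\phi_\alpha\in\ell^2(\mathbb Z)$ that vanishes on the negative integers, is nonnegative and nonincreasing on the rest, and satisfies
$$\langle\phi_\alpha,T_1\phi_\alpha\rangle=e^{-\rho(\alpha)}.$$
It exists by continuity along the normalized convex combinations of $\mathbf 1_{\{0\}}$ and $\mathbf 1_{\{0,\dots,q\}}$, for large $q$. The autocorrelation $\langle\phi_\alpha,T_j\phi_\alpha\rangle$ is nonnegative, even in $j$, and nonincreasing in $|j|$. Thus $\phi=\bigotimes_\alpha\phi_\alpha\in\ell^2(\mathbb Z^E)$ satisfies
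$$\langle\phi,T_u\phi\rangle\le\exp\Big(-\sum_{\alpha:\,u_\alpha\ne0}\rho(\alpha)\Big),$$
with equality when $u$ is $0$ or a single signed edge.

If $\partial u=\mathbf 1_y-\mathbf 1_x$, then the support of $u$ contains a path from $x$ to $y$. By the triangle inequality, the maximum of $\langle\phi,T_u\phi\rangle$ over such $u$ is $e^{-\rho(x,y)}$.

Fix $o\in Y$ and choose $u_x$ with $\partial u_x=\mathbf 1_x-\mathbf 1_o$. Put $\psi_x=T_{u_x}\phi$ and $L=\ker\partial$. Then
$$\max_{v\in L}\langle\psi_x,T_v\psi_y\rangle=e^{-\rho(x,y)}.$$

**Step 2: suppressing the other translations.** The image of $\partial$ is free, so $\mathbb Z^E=L\oplus L'$ for some subgroup $L'$. All the $\psi_x$ are supported in $L\times I$ for one finite set $I\subset L'$. Choose an integer $R\ge e^{\operatorname{diam}Y}$, and disjoint $R$-element sets $S_i$ of powers of two, for $i\in I$. Define unit vectors $g_x\in\ell^2(L\times\mathbb Z)$ by
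$$g_x(v,s)=R^{-1/2}\psi_x(v,i)\quad\text{if }s\in S_i,$$
and $g_x(v,s)=0$ for all other $s$.

We have $\langle g_x,T_{(v,0)}g_y\rangle=\langle\psi_x,T_v\psi_y\rangle$. A nonzero integer $t$ is a difference of two powers of two in at most one way. So Cauchy–Schwarz gives $\langle g_x,T_{(v,t)}g_y\rangle\le1/R$ for $t\ne0$. The maximal correlation over all of $L\times\mathbb Z$ is therefore $e^{-\rho(x,y)}$.

**Step 3: coding into $\mathbb Z$.** This step is taken from [DR, Proposition 4.1]. Identify $L\times\mathbb Z$ with $\mathbb Z^l$, and let $K$ be the union of the supports of the $g_x$. For a large integer $b$, the homomorphism $u\mapsto\sum_jb^{j-1}u_j$ is injective on $K-K$, and hence on $K$. Let $f_x$ be the push-forward of $g_x$. Injectivity on $K-K$ implies that the pairs $f_x,f_y$ and $g_x,g_y$ have the same nonzero correlations. This proves (14).

### 5.4. The lower bound in (b) and the rest of (c)

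Let $Y$ range over a family of bounded-degree expanders with graph metric $\rho$. Every map $\Phi:Y\to B$ satisfies
$$\mathbb E_{x,y\in Y}\|\Phi(x)-\Phi(y)\|^q\le C_B\,\mathbb E_{xy\text{ an edge}}\|\Phi(x)-\Phi(y)\|^q,\tag{15}$$
with $q=2$ when $B$ is a Hilbert space and $q=1$ when $B=L_1$. Lafforgue [La] constructed such a family for which (15) holds, with $q=2$, for every Banach space $B$ of nontrivial type.

At least half of all pairs of vertices are at distance at least $R$, for some $R\asymp\log|Y|$. Apply §5.3 to $(Y,\rho/R)$. In the resulting subset of $\Sigma$, adjacent vertices are at distance at most $\sqrt{2/R}$. At least half of all pairs are at distance at least $\sqrt{2-2/e}>1$.

By (15), this subset has $c_1\gtrsim\sqrt R$. For every large $N$ there are expanders with between $N/2$ and $N$ vertices, so (b) follows.

If $\varphi:\Sigma\to B$ is uniformly continuous, then the right side of (15) tends to $0$ as $|Y|\to\infty$. So there are pairs at distance greater than $1$ whose images are arbitrarily close, and $\varphi$ is not a uniform embedding.

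Finally, multiply all the vectors by $\sqrt R$. In $\ell^2(\mathbb Z)/\mathbb Z$, edges now have length at most $\sqrt2$, while half of all pairs are at distance at least $\sqrt R$. A coarse embedding would keep the right side of (15) bounded and make the left side unbounded. This completes the proof of Theorem 1. $\square$

## 6. Flat tori: proof of Theorem 4

As in [HR, ART], we combine Gaussian embeddings of quotients along a filtration of the lattice. We use the canonical filtration, with weights of total mass $O(n)$.

### Facts about lattices

Regard each lattice as a subset of its span. Let $\mu$ denote the covering radius, and put $\Theta_s(A)=\sum_{v\in A}e^{-\pi|v|^2/s^2}$. For a primitive sublattice $\Lambda'\subset\Lambda$, the quotient $\Lambda/\Lambda'$ is the projection of $\Lambda$ orthogonal to $\Lambda'$. A lattice is *stable* if it has determinant $1$ and all its sublattices have determinant at least $1$.

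The first two facts below are standard; see [RS].

1. Every lattice $L$ has a filtration $0=L_0\subset\dots\subset L_l=L$ by primitive sublattices such that $L_i/L_{i-1}=s_i\Lambda_i$, with $\Lambda_i$ stable and $0<s_1<\dots<s_l$. The dual of a stable lattice is stable.

2. For primitive $\Lambda'\subset\Lambda$,
$$\mu(\Lambda)^2\le\mu(\Lambda')^2+\mu(\Lambda/\Lambda')^2,\qquad\Theta_s(\Lambda)\le\Theta_s(\Lambda')\,\Theta_s(\Lambda/\Lambda').$$
Also $e^{-\pi|x|^2/s^2}\Theta_s(\Lambda)\le\Theta_s(\Lambda+x)\le\Theta_s(\Lambda)$ for all $x$.

3. There is a universal $C_0\ge1$ such that $\mu(\Lambda)^2\le C_0q$ for every stable lattice of rank $q$. Indeed, Regev and Stephens-Davidowitz [RS, Theorem 6.7] bound $\mu(\Lambda)$ by $\sqrt{3q}$ times the largest isotropic constant of a symmetric convex body of dimension at most $q$. Klartag and Lehec [KL] proved that isotropic constants are universally bounded.

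Let $\Lambda$ be stable of rank $q$. The integral of $\Theta_{1/s}(\Lambda^*+x)$ over the Voronoi cell of $\Lambda^*$ is $s^{-q}$. That cell has volume $1$, so facts 2 and 3 give $s^{-q}\ge e^{-\pi C_0qs^2}\Theta_{1/s}(\Lambda^*)$. By Poisson summation,
$$\Theta_s(\Lambda)=s^q\Theta_{1/s}(\Lambda^*)\le e^{\pi C_0qs^2}.\tag{16}$$

### The embedding

Let $n_i$ be the rank of $\Lambda_i$. For $s>0$, let $i(s)=\#\{i:s_i\le s\}$, and let $\Pi_s$ be the projection orthogonal to $L_{i(s)}$. Put
$$M_s=\Pi_sL,\qquad w(s)=\sum_in_i\min\{s_i/s,\ s/s_i\}^2.$$
Then $\sum_{s\in2^{\mathbb Z}}w(s)\le3n$. Facts 2 and 3 give $\mu(L_{i(s)})^2\le C_0s^2w(s)$. Together with fact 2 and (16), this yields
$$\operatorname{dist}(x,L)^2\le\operatorname{dist}(\Pi_sx,M_s)^2+C_0s^2w(s),\qquad\Theta_{2s}(M_s)\le e^{4\pi C_0w(s)}.\tag{17}$$

The function $\kappa_s(x)=\Theta_s(M_s+\Pi_sx)/\Theta_s(M_s)$ is $L$-periodic, and it is positive definite by Poisson summation. So $1-\kappa_s(x-y)$ is a squared Hilbertian pseudometric on $\mathbb R^n/L$. Define
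$$Q(x)=\sum_{s\in2^{\mathbb Z}}s^2w(s)\big(1-\kappa_s(x)\big).$$
Writing $D=\operatorname{dist}(x,L)$, it suffices to prove that $D^2\lesssim Q(x)\lesssim nD^2$. The upper bound holds because $1-\kappa_s(x)\le\pi D^2/s^2$, by fact 2.

### The lower bound

Assume $D>0$, and fix a sufficiently small universal $\varepsilon<1/(2C_0)$. The function
$$a(s)=s^2w(s)=\sum_in_i\min\{s_i^2,\ s^4/s_i^2\}$$
is nondecreasing and satisfies $a(2s)\le16a(s)$. It tends to $0$ as $s\to0$, and by (17) it is at least $D^2/C_0$ for large $s$. Choose $s\in2^{\mathbb Z}$ with
$$\varepsilon D^2/16\le a(s)\le\varepsilon D^2.$$
Let $z$ be a shortest vector in $M_s+\Pi_sx$. By (17), $D^2/2\le|z|^2\le D^2$.

**Case 1: $s\le D$.** By fact 2 and (17), for small $\varepsilon$,
$$\kappa_s(x)\le e^{-3\pi|z|^2/(4s^2)}\,\Theta_{2s}(M_s+z)\le\exp\Big[\Big(-\frac{3\pi}8+4\pi C_0\varepsilon\Big)\frac{D^2}{s^2}\Big]\le e^{-1}.$$
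Hence $Q(x)\ge(1-e^{-1})a(s)\gtrsim D^2$.

**Case 2: $s>D$.** Now $w(s)\le\varepsilon$. Put $b=\sum_{s_i>s}n_i/s_i^2$. Then $b>0$ because $z\ne0$, and $bs^2\le\varepsilon$. Choose $t\in2^{\mathbb Z}$ with $t\ge s$ and $\varepsilon/4<bt^2\le\varepsilon$. No $s_i$ lies in $(s,t]$, since that would force $bt^2\ge1$. Thus $\Pi_t=\Pi_s$ and $\varepsilon/4\le w(t)\le2\varepsilon$.

Put $u=|z|/t\le1$. Pairing $v$ with $-v$ gives
$$\Theta_t(M_t+z)=e^{-\pi u^2}\sum_{v\in M_t}e^{-\pi|v|^2/t^2}\cosh\frac{2\pi\langle v,z\rangle}{t^2}.$$
For $y\ge0$ we have $\cosh(2\pi uy)-1\le u^2e^{2\pi y}$ and $e^{-\pi y^2+2\pi y}\le e^{4\pi/3}e^{-\pi y^2/4}$. Apply these with $y=|v|/t$ to the terms with $v\ne0$. By (17), for small $\varepsilon$,
$$\kappa_t(x)\le e^{-\pi u^2}\Big(1+e^{4\pi/3}\big(\Theta_{2t}(M_t)-1\big)u^2\Big)\le e^{-\pi u^2}(1+u^2)\le e^{-u^2}.$$
Therefore $Q(x)\ge t^2w(t)u^2/2\ge\varepsilon|z|^2/8\gtrsim D^2$. $\square$
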